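\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\CC}{\mathbf C}
\newcommand{\OO}{\mathcal O}
\newcommand{\C}{\mathcal C}
\newcommand{\Q}{\mathcal Q}
\newcommand{\N}{\mathcal N}
\newcommand{\K}{\mathcal K}
\newcommand{\HH}{\mathcal H}
\newcommand{\fS}{\mathfrak S}
\newcommand{\Db}{\bar D}
\newcommand{\ab}{\bar\alpha}
\newcommand{\ph}{\varphi}
\newcommand{\rig}{\mathrm{rig}}
\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\dlog}{dlog}
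\DeclareMathOperator{\pp}{pp}
\DeclareMathOperator{\mv}{mv}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\cond}{cond}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title{Swan conductors and the lifting problem\\ in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Oort conjecture, proved by Obus--Wewers and Pop, says that a wild character of $k((t))$ with Swan conductor $s$ is the reduction of a character in characteristic zero with $s+1$ branch points. We prove the corresponding statement in every dimension $d$, for classes in $H^d(-,\ZZ/N(d-1))$. Take a hypersurface in $\PP^d_k$ or in a smooth henselian germ, with arbitrary singularities and multiplicities, and a class on its complement. The pair lifts to characteristic zero if and only if Kato's Swan conductor along each component is less than the multiplicity of that component. For $d=2$, every Brauer class of $k(x,y)$ thus has a lift whose ramification curve reduces to its conductor. For $d=1$, we obtain a new proof of the Oort conjecture.
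\end{abstract}

\section{Introduction}

\subsection{The lifting problem}

Let $k$ be an algebraically closed field of characteristic $p>0$. Oort conjectured that every cyclic cover of smooth projective $k$-curves is the good reduction of a cyclic cover in characteristic zero. Standard reductions (\cite{GM}, \cite{Katz}) leave the case of a character $\bar\chi\in H^1(\PP^1_k-\{0\},\ZZ/p^n)$, with Swan conductor $s$, say. Characters in characteristic zero that reduce to $\bar\chi$ are plentiful, and the difficulty lies in their branch points. At least $s+1$ of these specialize to $0$, and good reduction requires exactly $s+1$. The conjecture therefore says that $\bar\chi$ lifts \emph{together with the divisor} $(s+1)\cdot 0$. In other words, wild ramification always comes from a collision of tame ramification, and the conductor counts what has collided.

In this form the question makes sense in any dimension. Write
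\[
H^r_N(-)=H^r_{\text{\rm\'et}}(-,\ZZ/N(r-1)),
\]
where $\ZZ/p^n(j)=W_n\Omega^j_{\log}[-j]$ in characteristic $p$. For a field, $H^1_N$ consists of characters and $H^2_N$ is the $N$-torsion of the Brauer group. For a function field in $d$ variables over $k$, the last of these groups that can be nonzero is $H^d_N$.

Let $L$ be a henselian discretely valued field with residue field $E$. Kato \cite{K89} attaches a Swan conductor $\sw(\alpha)\ge 0$ to each $\alpha\in H^r_N(L)$. He also defines an injection
\[
\mathbf i\colon H^r_N(E)\to H^r_N(L).
\]
On the prime-to-$p$ part, $\mathbf i$ is inflation. On the $p$-part, it sends $\bar\chi\cup\{\bar b_1,\dots,\bar b_{r-1}\}$ to $\chi\cup\{b_1,\dots,b_{r-1}\}$, where $\chi$ is the unramified character lifting $\bar\chi$ and the $b_j$ are units lifting the $\bar b_j$.

Let $W=W(k)$ and $d\ge1$. Let $X$ be either $\PP^d_W$ (the \emph{global case}) or the henselization of $\mathbb A^d_W$ at the origin of its special fiber (the \emph{local case}).

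\begin{prob}[The lifting problem in dimension $d$]\label{prob}
Let $\Db\ne0$ be an effective divisor on $X_k$, and let $\ab\in H^d_N(X_k-\Db)$. Can one find a discrete valuation ring $R$ finite over $W$, with fraction field $K$, an effective relative divisor $D\subset X_R$, and a class $\alpha\in H^d_N(X_K-D_K)$ with the following properties?
\begin{enumerate}
\item[(i)] The special fiber of $D$ is $\Db$, multiplicities included.
\item[(ii)] One has $\alpha=\mathbf i(\ab)$ over the completion of the function field of $X_R$ along $X_k$.
\end{enumerate}
If so, we say that $(\Db,\ab)$ \emph{lifts}.
\end{prob}

\subsection{Previously known results}

For $d=1$, the Oort conjecture was proved for characters of order $p$ by Oort, Sekiguchi and Suwa \cite{OSS}, and for order $p^2$ by Green and Matignon \cite{GM}. Obus and Wewers \cite{OW} treated order $p^n$ by induction on $n$, under a condition on the ramification breaks. Pop \cite{Pop} removed that condition by a deformation in characteristic $p$. Much of the further work concerns noncyclic groups, especially dihedral ones; see \cite{BW}, \cite{Ob}, and the recent preprints \cite{KR}, \cite{Ha}. All of these results are about curves.

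For $d\ge2$, one can lift $\ab$ by writing it in terms of characters and symbols and lifting each term. This gives no useful control of $D$. We know of no earlier general result on Problem \ref{prob} for $d\ge2$, even for $N=p$. The method of \cite{OW} moves the branch points one at a time, and it has no evident analogue when the branch locus is a hypersurface.

Several of our tools are borrowed. The $q$-divided power envelopes are those of Bhatt and Scholze \cite{BS}, and we use tilting \cite{Sch} and a geometric version of Herr's complex \cite{He}. The passage from Cartier-invariant forms to Galois cohomology is modeled on the work of Coleman and Fontaine in Iwasawa theory (see \cite{CC}). The Cartier operator on forms with poles along a hypersurface goes back to Dwork and Katz (see \cite{BV}). In dimension one, a Cartier equation already governs the position of the branch points in \cite{OW}, and flatness replaces a Jacobian condition in \cite{KR} and \cite{Ha}.

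\subsection{Main result}

For a prime divisor $Z$ of $X_k$, let $\sw_Z(\ab)$ be the Swan conductor of $\ab$ over the henselization of the function field at $Z$.

\begin{thm}\label{Tmain}
Let $d$, $N$ and $p$ be arbitrary. In both the global and the local case, $(\Db,\ab)$ lifts if and only if
\begin{equation}\label{bound}
\sw_Z(\ab)<\operatorname{mult}_Z(\Db)\qquad\text{for every component $Z$ of $\Db$.}
\end{equation}
\end{thm}

Condition \eqref{bound} concerns only the generic points of $\Db$. Nothing is assumed about the singularities of $\Db$, or about the behavior of $\ab$ in codimension two.

\begin{cor}[Obus--Wewers, Pop]\label{Coort}
The Oort conjecture holds.
\end{cor}

For $\ab\in\Br(k(\PP^2))$, put $\cond(\ab)=\sum_Z(\sw_Z(\ab)+1)Z$. The sum is over the curves $Z$ such that $\ab\notin\Br(\OO_{\PP^2,Z})$.

\begin{cor}\label{Cbrauer}
Let $0\ne\ab\in\Br(k(\PP^2))$. There are $R$, a relative curve $D\subset\PP^2_R$ with special fiber $\cond(\ab)$, and a class $\alpha\in\Br(\PP^2_R-D)$ of the same order as $\ab$ that restricts to $\ab$. The curve $D_K$ is reduced and is the ramification curve of $\alpha$.
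\end{cor}

\begin{exa}
The division ring of the Weyl algebra is the cyclic algebra $[x_1x_2,x_2)$ over $k(x_1,x_2)$. Its conductor is three times the line at infinity $z_0=0$. With $\varpi=\zeta_p-1$, it lifts to the symbol algebra $(1+\varpi^px_1x_2,\,x_2)$. This is ramified along the cubic $z_0(z_0^2+\varpi^pz_1z_2)=0$.
\end{exa}

\begin{rem}
\begin{enumerate}
\item[(i)] Our proof does not use the case $d=1$, and involves no induction on $d$ or on the order of $\ab$.
\item[(ii)] We obtain no bound on $R$.
\item[(iii)] For $d\ge2$ we make no claim about other projective varieties, on which $\Db$ itself need not lift. The local case concerns henselian rings, not complete ones.
\end{enumerate}
\end{rem}

\subsection{Outline of the paper}

In \S\ref{Switt} we describe $p$-primary classes by differential forms. In \S\ref{Sred} we reduce the existence of lifts to Theorem \ref{Tsetup}, and deduce the corollaries. The necessity of \eqref{bound} is shown in \S\ref{Slower}. In \S\ref{Senv} we write down a system of equations in characteristic $p$, depending on a parameter $t$, whose unknowns include the coefficients of the hypersurface. The main argument is in \S\ref{Sproof}: the pair $(\Db,\ab)$ gives a solution with $t=0$, this solution deforms to $t\neq0$, and untilting turns the deformed solution into a lift. Three technical results are proved in \S\ref{Stech}.

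\subsection{Conventions}

We write $W_n=W/p^n$, $\sigma$ for the Frobenius of Witt vectors of a perfect field, and $f^{[j]}=f^j/j!$. Homogeneous coordinates on $\PP^d$ are $z_0,\dots,z_d$, and $x_i=z_i/z_0$. The \emph{torus} is the locus $z_0\cdots z_d\ne0$. We write $\{x_{\hat\imath}\}$ and $\dlog x_{\hat\imath}$ for the symbol and the wedge product formed from $x_1,\dots,x_d$ with $x_i$ omitted.

In the global case, $\Db$ is given by a form $\bar f$ of degree $e$. We choose coordinates so that $\bar f$ is monic in $z_0$ and divisible by no $z_i$. We put $\bar U=\PP^d_k-\Db$, and let $\bar Y$ be its intersection with the torus.

\section{Artin--Schreier--Witt theory in top degree}\label{Switt}

Let $U$ be affine and ind-\'etale over $\PP^d_k$. It lifts uniquely over $\PP^d_{W_n}$. We write $\OO(U)$ and $\Omega^r(U)$ for the functions and forms \emph{on this lift}. Let $\ph$ be the $\sigma$-linear Frobenius lift with $\ph(z_i)=z_i^p$.

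Over the torus, $\OO(U)=\bigoplus_{0\le v_i<p}x^v\ph(\OO(U))$. Define $\psi(\sum x^v\ph(g_v))=g_0$ and $\partial_i=x_i\,\partial/\partial x_i$. Then
\[
\psi(\ph(g)h)=g\psi(h),\qquad \partial_i\ph=p\ph\partial_i,\qquad \psi\partial_i=p\partial_i\psi .
\]
Let $F$ and $\C$ act on forms by applying $\ph$ and $\psi$ to the coefficients in the basis of products of the $\dlog x_i$. They preserve regularity along the coordinate hyperplanes, so they act on the sheaves $\Omega^r$ on all of $\PP^d_{W_n}$. We have
\[
\C F=1,\qquad dF=pFd,\qquad \C d=pd\C .
\]
We write a $(d-1)$-form as $\eta=\sum(-1)^{i-1}\eta_i\dlog x_{\hat\imath}$ and identify a $d$-form with its coefficient. Thus $d\eta=\sum\partial_i\eta_i$.

The lift $\ph$ determines a map $s\colon\Omega^\bullet(U)\to W_n\Omega^\bullet_U$ with $s(x_i)=[x_i]$. It induces an isomorphism
\begin{equation}\label{pres}
\Omega^{d-1}(U)\big/\big((F-1)\Omega^{d-1}(U)+d\Omega^{d-2}(U)\big)\;\cong\;H^d_{p^n}(U).
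\end{equation}
Indeed, by \cite[\S8.1]{BMS}, $\ZZ/p^n(d-1)$ is computed by the reduction modulo $p^n$ of the fiber of
\[
p^{1-d}\ph-1\colon\ p^{\max(d-1-\bullet,0)}\Omega^\bullet\to\Omega^\bullet
\]
on a $p$-adic lift. A cocycle of degree $d$ is a pair $(\eta,\omega')$ with $(pF-1)\omega'=d\eta$, and $pF-1$ is bijective. This gives \eqref{pres}. Over the torus, the class of $\eta$ is
\begin{equation}\label{symb}
\sum_i(-1)^{i-1}\bar\chi(\eta_i)\cup\{x_{\hat\imath}\},
\end{equation}
where $\bar\chi(g)$ is the Artin--Schreier--Witt character of $s(g)$.

\begin{lem}\label{Lrep}
Let $L$ be the henselization of $k(\PP^d)$ at a prime divisor $Z$, and let $\pi$ lift a uniformizer. A class in $H^d_{p^n}(L)$ with Swan conductor less than $m$ is represented by a form $\eta_Z$ such that $p\,d\eta_Z=0$, and such that $\pi^m\eta_Z$ and $d(\pi^m)\wedge\eta_Z$ are regular at $Z$.
\end{lem}

\begin{proof}
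The class is a sum of classes of forms $c\,\dlog[b_1]\cdots\dlog[b_{d-1}]$, where $b_j\in L^\times$ and $c=(c_0,\dots,c_{n-1})\in W_n(L)$ satisfies $p^{n-1-i}\operatorname{ord}(c_i)\ge1-m$. This is \cite[Theorem 3.2]{K89} for $d=1$ and \cite[Theorem 1.3]{KM} in general. (The filtered de Rham--Witt forms of \cite{KM} are sums of these modulo exact forms, by the Leibniz rule and the identity $V^j[c]\,dV^i[b]=V^j[cb^{p^{j-i}}]\dlog[b]$ for $j\ge i$.)

Lift each nonzero $c_i$ and each $b_j$ to a unit times a power of $\pi$, and put
\[
g=\sum_i p^i\tilde c_i^{\,p^{n-1-i}},\qquad \eta_Z=g\dlog\tilde b_1\wedge\dots\wedge\dlog\tilde b_{d-1}.
\]
Then $p^{n-1}$ divides $dg$, and $\pi^{m-1}\eta_Z$ has at most logarithmic poles. This gives the three properties.

It remains to identify the class. We have $s(g)=F^{n-1}(c)$. Also $s(\dlog\tilde b_j)=\dlog[b_j]+dy_j$ with $y_j=\log(s(\tilde b_j)/[b_j])\in VW_{n-1}(L)$. Since $p^{n-1}y_j=0$, we have $y_j\,s(dg)=0$. So $s(\eta_Z)$ differs from $F^{n-1}(c)\prod_j\dlog[b_j]$ by an exact form, and has the required class.
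\end{proof}

\begin{lem}\label{Lomega}
Let $\ab\in H^d_{p^n}(\bar U)$. There is $\beta\in\Omega^{d-1}(\bar U)$ such that $\eta=(\C-1)\beta$ is closed and represents $\ab$. Put $\omega=d\beta$. Then every $\eta'\in\Omega^{d-1}(\bar Y)$ with
\[
\C\eta'=0,\qquad d\eta'=(F\C-1)\omega
\]
represents $\ab|_{\bar Y}$.
\end{lem}

\begin{proof}
Applying $F^n$ to any representative gives a closed one, $\eta$. If $f$ lifts $\bar f$ and $r\ge n$, then $\ph(f^{p^r})\equiv f^{p^{r+1}}$ modulo $p^n$. So the forms with poles bounded by $f^{p^r}$ make up a $\C$-stable $W$-module of finite length. As $\C$ is $\sigma^{-1}$-linear and $k$ is algebraically closed, $\C-1$ is surjective on this module. Hence $\beta$ exists.

The form $\eta''=(F\C-1)\beta=\eta+(F-1)\C\beta$ represents $\ab$ and satisfies the two equations. So $\eta'-\eta''$ is closed and lies in $\ker\C$. The complex $\ker\C$ is the sum, over $v\ne0$, of the Koszul complexes of the $\partial_i$ on $x^v\ph(\OO(\bar Y))$. There $\partial_i\equiv v_i$ modulo $p$, so some $\partial_i$ is invertible. Hence $\eta'-\eta''$ is exact.
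\end{proof}

\section{The reduction process}\label{Sred}

The existence of lifts will follow from the next statement.

\begin{thm}\label{Tsetup}
In the global case, let $N=p^n$ and assume \eqref{bound}. There are a complete algebraically closed extension $\CC$ of $W[1/p]$, a form $f$ over $\OO_\CC$ reducing to $\bar f$, and a class $\alpha\in H^d_N(\PP^d_\CC-\{f=0\})$ with the following property. On the affinoid $\{|x_i|=|f|=1\}$,
\[
\alpha=\sum_i(-1)^{i-1}\chi_i\cup\{x_{\hat\imath}\},
\]
where the $\chi_i$ are the unramified lifts of characters $\bar\chi_i$ of $\bar Y$, and $\sum(-1)^{i-1}\bar\chi_i\cup\{x_{\hat\imath}\}=\ab|_{\bar Y}$.
\end{thm}

\begin{proof}[Proof that \eqref{bound} is sufficient in Theorem \ref{Tmain}]
\emph{Step 1: the global case with $N=p^n$.} Choose a scheme $X'$, \'etale over the torus over $W$ and with special fiber $\bar Y$, to which the $\bar\chi_i$ lift. Let $\alpha'\in H^d_N(X'[1/p])$ be the corresponding sum. The classes $\alpha$ and $\alpha'$ agree over the completion of $\CC(x)$ for the Gauss valuation, hence over its henselization. So they agree on the generic fiber of a scheme $X''$, \'etale over $X'_{\OO_\CC}[1/f]$, whose special fiber is a nonempty open part of that of $X'_{\OO_\CC}$.

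All these data, and the equality, descend to a finitely generated $W$-subalgebra $B\subset\OO_\CC$. Let $\mathfrak p=B\cap\mathfrak m_\CC$. At a general closed point of $\Spec B/\mathfrak p$, the fiber of $X''$ is a nonempty open part of $\bar Y$, and $f$ specializes to $\bar f$. Since $B$ is flat over $W$, this point lifts to a homomorphism $B\to R$ with $R$ finite over $W$. Base change to $R$ gives a lift.

\emph{Step 2: the global case with any $N$.} Step 1 provides $D$ and a lift of the $p$-part of $\ab$. Let $U=\PP^d_R-D$ and let $l\ne p$ be prime. With coefficients $\ZZ/l^r$, smooth base change gives $H^d(U_{\bar K})=\varinjlim_{R'}H^d(U_{R'})$. So it suffices to show that the cokernel $G$ of $H^d(U_{\bar K})\to H^d(U_k)$ is zero.

Enlarge $K$ so that its Galois group acts trivially on $G$. By Artin vanishing, the fiber of $R\Gamma(U_{\bar K})\to R\Gamma(U_k)$ has cohomology $G$ in degree $d+1$ and none above. The Galois cohomology of this fiber is $R\Gamma(U,j_!\ZZ/l^r)$, where $j\colon U_K\to U$. As $K$ has $l$-cohomological dimension one,
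\[
G\cong H^1(K,G)=H^{d+2}(U,j_!\ZZ/l^r).
\]
By Gabber's affine Lefschetz theorem \cite[Exp.~XV]{ILO}, an affine flat $R$-scheme of finite type and relative dimension $d$ has $l$-cohomological dimension at most $d+1$. So $G=0$.

\emph{Step 3: the local case.} The pair $(\Db,\ab)$ is defined, and satisfies \eqref{bound}, on an \'etale neighborhood $X'$ of the origin in $\mathbb A^d_k$. Apply Gabber's presentation lemma \cite[Theorem 3.1.1]{CHK}. After shrinking $X'$, it gives an \'etale map to an affine open $V\subset\mathbb A^d_k$ which identifies $\Db_{\rm red}$ with a closed subscheme of $V$ whose full preimage is $\Db_{\rm red}$. Thus $\Db$ is the pullback of a divisor $\Db_V$.

Since $V$ is affine, $H^{d+1}(V,\ZZ/N(d-1))=0$. By excision there is $\ab_V\in H^d_N(V-\Db_V)$ such that $\ab-\ab_V$ extends to $X'$. This difference vanishes on the strictly henselian scheme $X_k$. Add a large multiple of $\PP^d_k-V$ to the closure of $\Db_V$, and lift the resulting divisor together with $\ab_V$ by Step 2. Lifting the coordinates of $X_k\to\mathbb A^d_k$ gives an ind-\'etale map $X\to\mathbb A^d_W$. Pull back along this map.
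\end{proof}

\begin{proof}[Proof of Corollary \ref{Coort}]
Apply Theorem \ref{Tmain} to $((s+1)\cdot0,\bar\chi)$. The lift has \'etale reduction $\bar\chi$ and at most $s+1$ branch points, all specializing to $0$. Such a character has good reduction, by the criterion of Kato and Green--Matignon (\cite[\S3.4]{GM}; see also \cite[\S5.3]{OW}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cbrauer}]
Let $N$ be the order of $\ab$, and let $\Db=\cond(\ab)$. By purity \cite{Ce} and the flat Kummer sequence, $\ab$ comes from $H^2_N(\bar U)$. Take a lift $(D,\alpha)$. The Brauer class $\mathbf i(\ab)$ extends over the valuation ring. So $\alpha\in\Br(\PP^2_R-D)$ by purity, and it restricts to $\ab$.

Let $D'\le D$ be the closure of the ramification curve of $\alpha$. Again $\alpha\in\Br(\PP^2_R-D')$, so $D'_k$ has the same support as $\Db$. The necessity of \eqref{bound} gives $D'_k\ge\Db$. Hence $D'=D$.
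\end{proof}

\section{The lower bound}\label{Slower}

\begin{proof}[Proof that \eqref{bound} is necessary in Theorem \ref{Tmain}]
We may take $N=p^n$. Let $(D,\alpha)$ be a lift. In either case it is defined on a smooth $R$-scheme of finite type. Suppose that $s=\sw_Z(\ab)\ge m=\operatorname{mult}_Z(\Db)\ge1$.

Extend scalars from $W$ to $W(k')$, where $k'$ is the perfection of $k(\tau)$, and put $E=k'(Z)$. The group $H^d_p(E)$ is a quotient of the one-dimensional $E$-vector space $\Omega^{d-1}_E$. It is nonzero, because iterated residues at a smooth $k$-point of $Z$ detect $H^1(k',\ZZ/p)\neq0$.

Let $\pi$ be a uniformizer at $Z$. By \cite[Theorem 5.1]{K89}, and because $\Omega^d_{k(Z)}=0$, the refined Swan conductor of $\ab$ is a nonzero form $\nu\in\Omega^{d-1}_{k(Z)}$ with the following property. For $h$ regular at $Z$, the residue of $\{\ab,1+\pi^sh\}$ in $H^d_N(E)$ is the class of $\pm h\nu$. Choose $h$ so that this class is nonzero.

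Let $S$ be the two-dimensional local ring of the total space at $Z$. Let $f\in S$ be an equation of $D$, and let $\varpi$ be a uniformizer of $R$. As $s\ge m$, the element $1+\pi^sh$ lifts to a unit $u\in1+fS$. Consider $\{\alpha,u,\varpi\}\in H^{d+2}_N(\operatorname{Frac}S)$. Its residues at the height one primes of $S$ are as follows.
\begin{itemize}
\item At a prime not containing $\varpi f$, the residue is zero, since everything is unramified.
\item At a prime containing $f$, it is zero, since $u$ is an $N$th power in the henselization.
\item At $(\varpi)$, it is $\pm\{\ab,1+\pi^sh\}$, since $\alpha=\mathbf i(\ab)$.
\end{itemize}
As $[E:E^p]=p^{d-1}$, the residue maps form a complex \cite[Proposition 1.7]{K86}. So the residue of $\{\ab,1+\pi^sh\}$ at $Z$ is zero, a contradiction.
\end{proof}

\section{Envelopes and the Frobenius equation}\label{Senv}

\subsection{Geometric setup}

Let $f=z_0^e+\sum a_vz^v$ be the universal form of degree $e$ that is monic in $z_0$, and let $M$ be the number of its coefficients $a_v$. Let $A$ be the $(p,q_1-1)$-adic completion of $\ZZ_p[q_1,a_v]$, with $\ph(q_1)=q_1^p$ and $\ph(a_v)=a_v^p$. Put
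\[
q=q_1^p,\qquad \mu=q-1,\qquad \xi=\frac{q-1}{q_1-1},\qquad \tilde\xi=\ph(\xi)=\frac{\ph(\mu)}{\mu}.
\]
Let $t$ be the image of $q_1-1$ in $A/p$. Let $P$ be the formal projective space over $A$. On each standard chart we regard $f$ as a function.

Let $\Q=\OO_P\{\ph(f)/\tilde\xi\}^\wedge$ be the $q$-divided power envelope of $(\xi,f)$. We use the following properties \cite[Corollary 16.8, Lemma 16.10]{BS}.
\begin{itemize}
\item $\Q$ is a sheaf of $\delta$-rings, completely flat over $A$, and $\ph(f)\in\tilde\xi\Q$.
\item There is a surjection of $\OO_P$-algebras $\Q\to\OO_P/(\xi,f)$ whose kernel $\N$ satisfies $\ph(\N)\subset\tilde\xi\Q$. We write $\ph_1=\ph/\tilde\xi$ on $\N$.
\item At $q_1=1$, the ring $\Q$ becomes the $p$-adic completion of $\OO_P[f^{[j]}:j\ge1]$, and $\N$ becomes the closed ideal generated by $p$ and the $f^{[j]}$.
\end{itemize}
At $q_1=1$ we have
\[
\ph_1(f^{[j]})=\frac{p^{j-1}}{j!}\big(\delta(f)+(p-1)!\,f^{[p]}\big)^j .
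\]
It follows that, at $q_1=1$ and modulo $p^n$,
\begin{align}
\ph_1(\N)&\subset\OO_P[f^{[p]}],\label{fin}\\
\ph_1(\OO_Pf^{[j]})&\subset\OO_P+p\Q\qquad(j\ge2).\label{contr}
\end{align}
For \eqref{contr}, note that $p$ divides $p^{j-1}/j!$ unless $p=2$ and $j$ is a power of $2$. In that case use $(f^{[2]})^2\in2\Q$. The right side of \eqref{fin} is coherent, since $f^{[p]}$ is nilpotent modulo $p^n$.

\subsection{The Frobenius equation}

Let $\K=[\OO_P\to\Q]$, in degrees $0$ and $1$, and put $\Lambda=H^d(P,\K)$. The charts $z_i\ne0$ with $1\le i\le d$ cover the hypersurface. So $R\Gamma(P,\K)$ is the augmented \v Cech complex
\begin{equation}\label{cech}
A\to\check C^0(\Q)\to\dots\to\check C^{d-1}(\Q).
\end{equation}
Let $g=\binom{e-1}{d}$. Put $\epsilon_j=1$ for $j\le g$, and $\epsilon_j=0$ for $j>g$.

\begin{prop}\label{Pbasis}
The module $\Lambda$ has a topological $A$-basis $(e_j)_{j\ge1}$ such that $e_1,\dots,e_g$ map to a basis of $H^d(P_{A/\xi},\OO(-e))$, and each $\xi^{\epsilon_j}e_j$ comes from $\check C^{d-1}(\N)$. Write
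\[
\ph_1(\xi^{\epsilon_j}e_j)=\sum_i\Phi_{ji}e_i,\qquad\Phi_{ji}\in A.
\]
There is a finite set $J\supset\{1,\dots,g\}$ such that $\Phi_{ji}\in(p^n,q_1-1)$ for all $j$ and all $i\notin J$.
\end{prop}

\begin{proof}
Modulo $(p,q_1-1)$, the sheaf $\Q$ is $\bigoplus_{j\ge0}(\OO_P/f^p)f^{[pj]}$. Each summand has a finite filtration with quotients of the form $(\OO_P/f)(-ei)$, and $i=0$ occurs just once. The hypersurface is finite over $\PP^{d-1}$, and $\OO_P/f$ has direct image $\bigoplus_{0\le r<e}\OO(-r)$. So the reduction of \eqref{cech} has cohomology only in degree $d$. There it is an extension of the free module $H^d(\OO(-e))$ of rank $g$ by a free $\FF_p[a]$-module.

By complete flatness, any lift of an adapted basis is a topological basis of $\Lambda$. Modify the $e_j$ with $j>g$ by combinations of $e_1,\dots,e_g$, so that they map to zero in $H^d(P_{A/\xi},\OO(-e))$. The kernel of the map from $\Lambda$ to this group is the image of $\check C^{d-1}(\N)$. The last assertion follows from \eqref{fin} and the finiteness of coherent cohomology.
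\end{proof}

Let $B$ be a $t$-adically complete $\FF_p[t,a]$-algebra. Map $A$ to $W_n(B)$ by $q_1\mapsto[1+t]$ and $a_v\mapsto[a_v]$.

\begin{defn}
A \emph{solution over $B$} is a family $y_j\in W_n(B)$ with
\begin{equation}\label{frob}
\tilde\xi^{\,\epsilon_j}\ph(y_j)=\sum_i\Phi_{ji}\,y_i\qquad(j\ge1).
\end{equation}
\end{defn}

We identify a solution with the $A$-linear map $\ell\colon\Lambda\to W_n(B)$ given by $\ell(e_j)=y_j$. Equation \eqref{frob} implies
\begin{equation}\label{equiv}
\ell\circ\ph=\tilde\xi\cdot\ph\circ\ell,\qquad\text{and hence}\qquad(\mu\ell)\circ\ph=\ph\circ(\mu\ell).
\end{equation}

\section{Proof of Theorem \ref{Tsetup}}\label{Sproof}

\subsection{Plan of the proof}

Fix $(\Db,\ab)$ as in Theorem \ref{Tsetup}, and $\beta,\eta,\omega$ as in Lemma \ref{Lomega}. There are three parts.
\begin{description}
\item[Part A.] We extend the polar part of $\omega$ to a solution $\bar\ell$ over $k$, with $t=0$ and $f=\bar f$.
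\item[Part B.] We deform $\bar f$ and $\bar\ell$ to a solution over a valuation ring in which $t\ne0$.
\item[Part C.] We untilt. The functional $\mu\ell$ then defines a class $\alpha$, and we compute its restriction to the affinoid.
\end{description}
For orientation, take $d=n=1$. Roughly speaking, Part B then deforms the exact form $\omega$ to a form that becomes logarithmic after multiplication by $\mu$.

\subsection{Part A: the solution at $t=0$}

Specialize $A\to W$ by sending $q_1$ to $1$ and the $a_v$ to the Teichm\"uller lifts of the coefficients of $\bar f$. On $\PP^d_{W_n}$, let $\HH=\Omega^d[1/f]/\Omega^d$, and write $\pp$ (polar part) for the projection to $\HH$. The operator $\C$ acts on $\HH$. Maps from $\Q$ to $\HH$ factor through $\Q/p^n$, so we may ignore completions here.

\begin{lem}\label{Llocal}
At the generic point of each component $Z$ of $\Db$, there is an $\OO$-linear map $\lambda\colon\Q_Z\to\HH_Z$ with $\lambda(1)=\pp(\omega)$ and
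\begin{equation}\label{lam}
\lambda(y)=\C\lambda(\ph_1y)\qquad(y\in\N).
\end{equation}
\end{lem}

This is the only place where \eqref{bound} is used. The proof is in \S\ref{Slocal}.

Together these maps give $\lambda\colon\Q\to\bigoplus_Z\HH_Z$. A hypersurface has no embedded points, so $\HH$ is a subsheaf of the target. We claim that $\lambda(p^r\Q)\subset\HH$ for all $r\geq 0$, and argue by descending induction from $r=n$. On $p^r\OO$ the claim holds because $\lambda(1)=\pp(\omega)$. On $p^r\OO f^{[j]}$ with $j\ge2$ it follows from \eqref{lam}, \eqref{contr} and the induction hypothesis.

We therefore have a map of complexes
\begin{equation}\label{toomega}
(\omega,\lambda)\colon\ \K\longrightarrow[\Omega^d[1/f]\to\HH]\simeq\Omega^d.
\end{equation}
Let $\bar\ell\colon\Lambda\to H^d(\PP^d_{W_n},\Omega^d)=W_n$ be the induced map. The target is generated by $\dlog x_1\wedge\dots\wedge\dlog x_d$, so $\C$ acts on it as $\sigma^{-1}$. By \eqref{lam}, $\sigma\bar\ell(y)=\bar\ell(\ph_1y)$ for $y\in\check C^{d-1}(\N)$. Taking $y=p^{\epsilon_j}e_j$ shows that $\bar\ell$ is a solution over $k$.

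\subsection{Part B: deforming the solution}

Let $y_{j,r}$, for $0\le r<n$, be the Witt coordinates of $y_j$. Let $G_{j,r}$ be the difference of the $r$th Witt coordinates of the two sides of \eqref{frob}. Modulo any power of $t$, this is a polynomial in finitely many variables. By Proposition \ref{Pbasis}, the system has the following shape modulo $t$.
\begin{itemize}
\item For $j\in J$, the equation $G_{j,r}$ involves only $a$ and $y_J=(y_i)_{i\in J}$.
\item For $j\notin J$, it is $y_{j,r}^p$ minus a polynomial in $a$ and $y_J$.
\end{itemize}
Let $\mathcal M\subset\mathbb A^{M+n|J|}_{\FF_p}$ be cut out by the $n|J|$ equations of the first kind.

\begin{prop}\label{Pdim}
We have $\dim\mathcal M\le M$.
\end{prop}

The proof is in \S\ref{Sdim}. Thus $\mathcal M$ is a complete intersection.

\begin{prop}\label{Pdeform}
There are a complete algebraically closed extension $\CC^\flat$ of $k((t))$, elements $a_v\in\OO_{\CC^\flat}$, and a solution $\ell$ over $\OO_{\CC^\flat}$, which reduce to $\bar f$ and $\bar\ell$ modulo the maximal ideal.
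\end{prop}

\begin{proof}
The pair $(\bar f,\bar\ell)$ gives a $k$-point of $\mathcal M$. By Proposition \ref{Pdim} there are $h_0,\dots,h_M\in k[a,y_J]$ such that it is the only point of $\mathcal M_k$ with $h_0\ne0$ and $h_1=\dots=h_M=0$. Put
\[
B_s=(k[t]/t^s)[a,\,y_{j,r},\,h_0^{-1}]\big/(G_{j,r},\,h_1,\dots,h_M),
\]
where all $j$ and $r$ occur. By the shape of the system, $B_1$ is local with residue field $k$, and every element of its maximal ideal is nilpotent.

Take a finite set of these equations that includes $h_1,\dots,h_M$ and those with $j\in J$. Take a finite set of variables that includes $a$, $y_J$ and all variables occurring in these equations. Modulo $t$, the dimension of the resulting scheme is the number of variables minus the number of equations. So the scheme is a relative complete intersection over $k[t]/t^s$, and is flat. Passing to the colimit, $B_s$ is flat over $k[t]/t^s$.

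Hence $B=\varprojlim B_s$ is $t$-adically complete and $t$-torsion free, with $B/t=B_1\ne0$. The nonzero Banach algebra $B[1/t]$ has a point in its Berkovich spectrum. This gives a map $B\to\OO_{\CC^\flat}$. It is local, because every element of the maximal ideal of $B$ has a power in $tB$.
\end{proof}

\subsection{Part C: untilting}

Let $A_{\inf}=W(\OO_{\CC^\flat})$, an $A$-algebra as before. Since $0<|t|<1$, the quotient $A_{\inf}/\xi$ is the ring of integers of a complete algebraically closed field $\CC$ of characteristic zero with tilt $\CC^\flat$ \cite{FF}. The images of the $q^{1/p^r}$ are primitive $p^r$th roots of unity, and we use them to drop Tate twists. The image of $f$ defines a hypersurface $D$ over $\OO_\CC$ lifting $\Db$. Let $U$ be its complement. All \'etale cohomology below has coefficients $\ZZ/p^n$.

\subsubsection{Cohomology of affinoids}

Now let $P$ be the formal projective space over $\OO_\CC$, and put
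\[
Y=\Spf\OO_\CC\langle x^{\pm1},f^{-1}\rangle,\qquad V=\Spf\OO_\CC\langle w^{\pm1},(1-w)^{-1}\rangle .
\]
Adjoining all $p$-power roots of the coordinates gives perfectoid formal schemes $P_\infty$, $Y_\infty$, $V_\infty$. On a perfectoid formal scheme over $\OO_\CC$, let $\EE=W_n(\OO^\flat[1/t])$. This Zariski sheaf is acyclic on affines. By tilting and Artin--Schreier--Witt theory, the fiber of $\ph-1$ on $\EE$ computes the \'etale cohomology of the generic fiber.

Let $\Gamma=\ZZ^d$ act on $Y_\infty$, the generator $\gamma_i$ multiplying $x_i^{1/p^r}$ by $q^{1/p^r}$. Then $R\Gamma(Y^\rig)$ is the Koszul complex of $\ph-1,\gamma_1-1,\dots,\gamma_d-1$ on $\EE(Y_\infty)$. We write a cocycle of degree $d$ as
\[
(u;v_1,\dots,v_d),\qquad (\ph-1)u=\sum_i(\gamma_i-1)v_i .
\]
The same applies to $V$ and $V^d$.

Let $E(Y)$ be the $\mu$-adic completion of $(A_{\inf}/p^n)[x^{\pm1},f^{-1}]$, and define $E(V)$ and $E(V^d)$ likewise. These rings map to $\EE(Y_\infty)$, $\EE(V_\infty)$, $\EE(V^d_\infty)$, compatibly with $\ph$ and $\Gamma$. On them $\Gamma$ acts trivially modulo $\mu$. A bar will denote reduction along $A_{\inf}\to W(\OO_\CC/\mathfrak m_\CC)$.

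\begin{lem}\label{Lunram}
A cocycle $(u;v_1,\dots,v_d)$ with $u\in\mu E(Y)$ and $v_i\in E(Y)$ has class $\pm\sum(-1)^{i-1}\chi_i\cup\{x_{\hat\imath}\}$, where $\chi_i$ is the unramified lift of $\bar\chi(\bar v_i)$.
\end{lem}

\begin{proof}
Since $\ph^r(\mu)\to0$, the operator $\ph-1$ is bijective on $\mu E(Y)$. So for $v\in E(Y)$ there are unique $u_j\in\mu E(Y)$ with $(\ph-1)u_j=(\gamma_j-1)v$. Together with $v$ they form a $1$-cocycle. It describes the torsor $\ph(y)-y=v$ with the descent datum $\gamma_jy=y+u_j$. This torsor is finite \'etale over the integral ring $\OO^\flat(Y_\infty)$, and the descent datum is trivial on the special fiber. So the cocycle defines the unramified lift of $\bar\chi(\bar v)$.

The Kummer class of $x_j$ is the character of $\Gamma$ dual to $\gamma_j$. The sum in the lemma is therefore represented, up to an overall sign, by a cocycle $(u';v_1,\dots,v_d)$ with $u'\in\mu E(Y)$. Then $(\ph-1)(u-u')=0$, so $u=u'$.
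\end{proof}

\begin{lem}\label{Lkummer}
Let $b=(1-w)^{-1}$. There is a unique $c\in E(V)$ with $\psi c=0$ and $(\gamma-1)c=\mu(\ph-1)b$. The class of $(b;c/\mu)$ in $H^1(V^\rig)$ is $s\{1-w\}+s'\{w\}$, where $s,s'\in\ZZ/p^n$ and $s$ is a unit.
\end{lem}

The proof is in \S\ref{Skummer}.

\subsubsection{The class $\alpha$}

Let $\Q_\infty$ be the completed colimit of $\Q\widehat\otimes_AA_{\inf}$ along $\ph$. On each chart it is a perfect prism, so $\Q_\infty/\xi$ defines a perfectoid formal scheme $D_\infty$, affine over $P_\infty$ \cite[Lemma 3.9, Theorem 3.10]{BS}. Since $\ph(f)\in\ph(\xi)\Q$, we have $f\in\xi\Q_\infty$. So $D_\infty\to P$ factors through $D$.

For $\fS=\Spf\OO_\CC$ or $\fS=Y_\infty$, put
\[
\K_\fS=[\EE_{P_\infty\times\fS}\to\EE_{D_\infty\times\fS}].
\]
Its cohomology is computed by the analogue of \eqref{cech}, which lies in degrees $0,\dots,d$. By \eqref{equiv}, the functional $\mu\ell$ extends to the colimit along $\ph$, by the rule $\ph^{-r}(y)\mapsto\ph^{-r}(\mu\ell(y))$. By continuity and linearity it then extends to a map
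\[
L_\fS\colon R\Gamma(\K_\fS)\to\EE(\fS)[-d].
\]
This map is $\EE(\fS)$-linear and commutes with $\ph$. For $\fS=Y_\infty$ it also commutes with $\Gamma$, which acts through the second factor only.

Pull back to the perfectoid spaces, apply $L_\fS$, and take derived invariants. We obtain maps on relative \'etale cohomology
\begin{align*}
\kappa&\colon R\Gamma(\PP^d_\CC,D_\CC)\to\ZZ/p^n[-d],\\
\kappa_Y&\colon R\Gamma(\PP^d_\CC\times U_\CC,D_\CC\times U_\CC)\to R\Gamma(Y^\rig)[-d].
\end{align*}
By the K\"unneth formula, the source of $\kappa_Y$ is $R\Gamma(\PP^d_\CC,D_\CC)\otimes^{\mathbf L}R\Gamma(U_\CC)$. Since $L_{Y_\infty}$ is the linear extension of $L_{\Spf\OO_\CC}$, the map $\kappa_Y$ is the tensor product of $\kappa$ with restriction to $Y^\rig$.

The diagonal of $U_\CC$ is closed in $\PP^d_\CC\times U_\CC$ and disjoint from $D_\CC\times U_\CC$. So it has a relative cycle class $[\Delta]$ of degree $2d$. Define
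\[
\alpha=(\kappa\otimes1)[\Delta]\in H^d(U_\CC).
\]
Then $\alpha|_{Y^\rig}=\kappa_Y[\Delta]$.

\subsubsection{A cocycle for $\alpha$}

On $P\times Y$, write $z$ for the affine coordinates of the first factor, and put $w_i=x_i/z_i$. Let $\mathfrak W\cong V^d\times Y$ be the open part where all $z_i$ and $1-w_i$ are units. Let $\Delta$ be the diagonal in the underlying topological space of $P\times Y$. Over the torus, the sets $w_i\ne1$ cover the complement of $\Delta$. So there is a Mayer--Vietoris map
\[
\mv\colon R\Gamma(\mathfrak W,\mathcal F)\to R\Gamma_\Delta(\mathcal F)[d],
\]
natural in the complex of Zariski sheaves $\mathcal F$.

First let $\mathcal F$ be the derived direct image of $\ZZ/p^n$ from the generic fiber. The diagonal is the transversal intersection of the divisors $w_i=1$. So $\mv$ carries the symbol $\{1-w_1,\dots,1-w_d\}$ to a class that maps to $\pm[\Delta]$. If some entry $1-w_i$ is replaced by $w_i$, the symbol extends across $w_i=1$, and $\mv$ kills it. By Lemma \ref{Lkummer}, a unit multiple of $[\Delta]$ is therefore the image of the external product of $d$ copies of $(b;c/\mu)$. Up to sign, this product is the cocycle $(h_0;h_1/\mu,\dots,h_d/\mu)$, where
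\[
h_0=\prod_jb(w_j),\qquad h_i=\prod_{j<i}(\ph b)(w_j)\cdot c(w_i)\cdot\prod_{j>i}b(w_j).
\]

Next let $\mathcal F=\EE_{P_\infty\times Y_\infty}$. As $\Delta$ does not meet $D\times Y$, we get a map
\[
T\colon\EE(V_\infty^d)\xrightarrow{\ \mv\ }R\Gamma_\Delta(\EE)[d]\to R\Gamma(\K_{Y_\infty})[d]\xrightarrow{\ L\ }\EE(Y_\infty).
\]
This is a morphism in the derived category of modules with commuting actions of $\ph$ and $\Gamma$. Its source and target lie in degree zero, so it is simply an equivariant homomorphism. By the naturality of $\mv$, the class $\kappa_Y[\Delta]$ is, up to a unit, that of $T$ applied to the cocycle above.

The same construction can be made before passing to the perfection, with $\K$ and $\ell$ in place of $\K_{Y_\infty}$ and $L$. It gives a linear map $T_0\colon E(V^d)\to E(Y)$. Since $L$ extends $\mu\ell$, we have $T=\mu T_0$ on $E(V^d)$. So a unit multiple of $\alpha|_{Y^\rig}$ is represented by
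\[
(\mu T_0h_0;\ T_0h_1,\dots,T_0h_d).
\]
Lemma \ref{Lunram} applies to this cocycle. We are free to multiply $\alpha$ by a unit. By \eqref{symb}, it remains to show that the form $\eta'$ with coefficients $\eta'_i=\overline{T_0h_i}$ is defined over $W_n$ and represents $\pm\ab|_{\bar Y}$.

\subsubsection{The reduction}

The functional $\ell$ reduces to $\bar\ell$, which is induced by \eqref{toomega}. Away from $D$, the map \eqref{toomega} is multiplication by $\omega$. On cohomology with support in a section, the trace map of projective space is the residue. Hence, up to a sign independent of $h$,
\[
\overline{T_0h}=R_{\bar h}(\omega),\qquad\text{where}\quad R_{\bar h}(\omega)=\Res_{z=x}\bar h(x/z)\,\omega(z)\,\frac{dz_1}{z_1}\cdots\frac{dz_d}{z_d}.
\]
Each $R_{\bar h}$ is a differential operator of finite order on the torus. So is $\ph\psi$, modulo $p^n$. Identities between such operators can be checked on monomials.

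In one variable, the residue theorem shows that $R_{\bar h}$ multiplies $x^j$ by
\begin{equation}\label{rj}
r_j(\bar h)=(\text{coefficient of $w^j$ in $\bar h$ at $0$})-(\text{coefficient of $w^j$ in $\bar h$ at $\infty$}).
\end{equation}
We have $r_j(b)=1$ for all $j$. Also $r_j(\ph b)$ is $1$ if $p\mid j$, and $0$ otherwise. The equations $\psi\bar c=0$ and $w\,d\bar c/dw=(\ph-1)b$ give $r_j(\bar c)=0$ if $p\mid j$, and $r_j(\bar c)=-1/j$ otherwise.

So $R_{\bar h_i}$ multiplies $x^j$ by $-1/j_i$ if $i$ is the first index with $p\nmid j_i$, and kills $x^j$ otherwise. In particular it is defined over $\ZZ/p^n$, and
\[
\ph\psi R_{\bar h_i}=0,\qquad\sum_i\partial_iR_{\bar h_i}=\ph\psi-1 .
\]
Thus $\C\eta'=0$ and $\pm d\eta'=(F\C-1)\omega$. By Lemma \ref{Lomega}, $\pm\eta'$ represents $\ab|_{\bar Y}$. This proves Theorem \ref{Tsetup}.\qed

\section{Proofs of technical results}\label{Stech}

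\subsection{Proof of Lemma \ref{Llocal}}\label{Slocal}

Let $S$ be the local ring of $\PP^d_W$ at $Z$, let $\pi\in S$ lift a uniformizer, and let $m=\operatorname{mult}_Z(\Db)$. Then $Q=\Q_Z$ is the divided power envelope of $(p,\pi^m)\subset S$. The ideal $\N_Z$ is generated as an $S$-module by $p$ and the $(\pi^m)^{[j]}$ with $j\ge1$. The generic point of $Z$ lies in the torus, so we identify forms with their coefficients. Polar parts do not change under henselization.

\emph{Step 1: a local primitive of $\omega$.} By \eqref{bound}, Lemma \ref{Lrep} and \eqref{pres}, we can write $\eta=\eta_Z+(F-1)\theta+d\nu$ over the henselization. Applying $p\,d$ gives $(pF-1)p\,d\theta=0$, so $p\,d\theta=0$. Put
\[
\beta'=\beta+F\theta+\sum_{0\le r<n}\C^rd\nu .
\]
Since $\C^nd\nu=0$, we find
\[
(\C-1)\beta'=\eta_Z,\qquad d\beta'=\omega .
\]
Write $\zeta_i$ for the coefficients of $\eta_Z$, so that $\psi\beta_i'=\beta_i'+\zeta_i$.

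\emph{Step 2: extending $\beta'$ to $Q$.} Choose a multiple $h\ge m$ of $p^n$ such that $\pi^h\beta'$ is regular. Then $\ph$ acts on $S'=S/(p^n,\pi^h)$. Let $\rho\colon Q\to S/(p^n,\pi^m)$ be the divided power homomorphism extending the projection.

Fix $r\ge1$ with $mp^r\ge h$. The map $\ph^r\colon S\to S'$ sends $\pi^m$ into $pS'$. So it extends to a divided power homomorphism $\rho_r\colon Q\to S'$. By uniqueness of such extensions, $\rho_r\ph=\ph\rho_r$, and $\rho_r$ reduces to $\rho\ph^r$ modulo $\pi^m$. Define $\Theta_i\colon Q\to\HH_Z$ by
\[
\Theta_i(y)=\psi^r\pp\big(\rho_r(y)\beta_i'\big)-\sum_{0\le j<r}\psi^j\pp\big(\rho(\ph^jy)\zeta_i\big).
\]
This map is $S$-linear. From $\psi\beta_i'=\beta_i'+\zeta_i$ we get
\begin{equation}\label{theta}
\Theta_i(1)=\pp(\beta_i'),\qquad\psi\Theta_i(\ph y)=\Theta_i(y)+\pp(\rho(y)\zeta_i).
\end{equation}

\emph{Step 3: differentiating.} Put
\begin{align*}
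\lambda(y)&=\sum_i\big(\partial_i\Theta_i(y)-\Theta_i(\partial_iy)\big),\\
\lambda'(y)&=\sum_i\big(\partial_i\pp(\rho(y)\zeta_i)-\pp(\rho(\partial_iy)\zeta_i)\big).
\end{align*}
Both maps are $S$-linear by the Leibniz rule, and $\lambda(1)=\pp(\omega)$. Let $y\in\N_Z$. Using $\psi\partial_i=p\partial_i\psi$, $\partial_i\ph_1=\ph\partial_i$ and \eqref{theta}, we obtain
\[
\psi\lambda(\ph_1y)=\sum_i\big(\partial_i\psi\Theta_i(\ph y)-\psi\Theta_i(\ph\partial_iy)\big)=\lambda(y)+\lambda'(y).
\]
Finally, Lemma \ref{Lrep} shows that $\lambda'$ kills the generators of $\N_Z$:
\begin{align*}
\lambda'(p)&=\pp(p\,d\eta_Z)=0,\\
\lambda'\big((\pi^m)^{[j]}\big)&=-\pp\Big(\rho\big((\pi^m)^{[j-1]}\big)\,d(\pi^m)\wedge\eta_Z\Big)=0.
\end{align*}
So $\lambda$ satisfies \eqref{lam}.\qed

\subsection{Proof of Proposition \ref{Pdim}}\label{Sdim}

For a form $f$ of degree $e$ in characteristic $p$, consider the Hasse--Witt operator $y\mapsto f^{p-1}y^p$ on the $g$-dimensional space $H^d(\PP^d,\OO(-e))$. Let $\varrho(f)$ be the rank of its high iterates. This function of $f$ is lower semicontinuous.

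By the first lemma below, the locus $\varrho=g-c$ in $\mathbb A^M$ has dimension at most $M-c$. By the second, the fibers of $\mathcal M$ over this locus have dimension at most $c$. Together they prove the proposition. The case $c=0$ of the first lemma is the generic invertibility of the Hasse--Witt matrix, due to Koblitz (see \cite{AS}).

\begin{lem}
Let $T\subset\PP^M$ be an irreducible closed set of forms, of codimension $c$. Then $\varrho\ge g-c$ at the generic point of $T$.
\end{lem}

\begin{proof}
Put $h(v)=\sum v_i^2$. Over $k((\tau))$, change coordinates on $\PP^M$ by $a_v=\tau^{h(v)}b_v$. The closure of $T$ over $k[[\tau]]$ has a special fiber of codimension $c$. This fiber contains a point where at most $c$ of the $b_v$ vanish. Lift that point over a finite extension. We get a form $f\in T$ with all $b_v$ integral, and all but at most $c$ of them units.

The space $H^d(\OO(-e))$ has the basis $\tau^{-h(v)}z^{-v}$, where $v$ runs over the exponents of degree $e$ with positive entries. The $(v,v')$ entry of the Hasse--Witt operator is the sum of the terms
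\[
\tau^{h(u_1)+\dots+h(u_{p-1})+h(v')-ph(v)}\,b_{u_1}\cdots b_{u_{p-1}},\qquad u_1+\dots+u_{p-1}+v'=pv .
\]
By strict convexity, the exponent of $\tau$ is positive unless $u_1=\dots=u_{p-1}=v'=v$. So the matrix is integral, and reduces to the diagonal matrix with entries $b_v^{p-1}$. Hence $\varrho(f)\ge g-c$.
\end{proof}

\begin{lem}
The fiber $\mathcal M_f$ over a closed point $f\in\mathbb A^M_{\FF_p}$ has dimension at most $g-\varrho(f)$.
\end{lem}

\begin{proof}
We count points over a field $\FF=\FF_{p^r}$ containing the coefficients of $f$. Let $\Lambda_J$ be the free $W_n(\FF)$-module on the $e_j$ with $j\in J$. It is stable under $\ph$. Its quotient $H$ by the elements $p^{\epsilon_j}e_j$ is $H^d(\OO(-e))$, on which $\ph$ induces the Hasse--Witt operator.

A point of $\mathcal M_f(\FF)$ is a linear form $\ell$ on $\Lambda_J$, and it satisfies $\ell\ph=p\sigma\ell$. So it lies in the $W_n(\FF)$-module $\Xi$ of linear forms with $\ell\ph^n=0$. Define $I,I'\colon\Xi\to W_n(\FF)^J$ by
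\[
I(\ell)_j=p^{\epsilon_j}\ell(e_j),\qquad I'(\ell)_j=\sigma^{-1}\sum_i\Phi_{ji}\ell(e_i).
\]
Then $\mathcal M_f(\FF)=\ker(I-I')$. The kernel of $I$ is dual to $H/\ph^nH$, so its length is at most $g-\varrho(f)$.

Tensor with $W(\FF)$ over $\ZZ_p$. Each module splits into $r$ Frobenius twists of itself. The linear map $I$ preserves the twists, and the semilinear map $I'$ shifts them cyclically. So $\ker(I-I')\otimes W(\FF)$ consists of the sequences $(\ell_s)_{s\in\ZZ/r}$ with $I\ell_{s+1}=I'\ell_s$. Each term determines the next one up to an element of $\ker I$. Taking lengths,
\[
\log_p|\mathcal M_f(\FF_{p^r})|\le n|J|+(r-1)(g-\varrho(f)).
\]
Now let $r$ grow and apply the Lang--Weil estimate.
\end{proof}

\subsection{Proof of Lemma \ref{Lkummer}}\label{Skummer}

We have $E(V)=\bigoplus_{0\le j<p}w^j\ph(E(V))$. The operator $(\gamma-1)/\mu$ preserves the $j$th summand, and there it is congruent to $j$ modulo $(p,\mu)$. So it is bijective on $\ker\psi$. Since
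\[
(\ph-1)b=-\sum_{0<j<p}w^j\ph(b)\in\ker\psi,
\]
the element $c$ exists and is unique.

Next we show that the class of $(b;c/\mu)$ is fixed by corestriction along the map $w\mapsto w^p$ from $V^\rig$ to itself. Let $\iota$ be the $A_{\inf}$-linear automorphism $w\mapsto w^{1/p}$ of $\EE(V_\infty)$. Then $\iota\gamma=\gamma^p\iota$ and $\iota b=\ph^{-1}b$. The corestriction is represented by
\[
\big(\iota b;\ (1+\gamma+\dots+\gamma^{p-1})\,\iota(c/\mu)\big).
\]
Both the second entry and $\ph^{-1}(c/\mu)$ lie in $\ph^{-1}(\ker\psi)[1/\mu]$, where $\gamma-1$ is injective. Both are sent by $\gamma-1$ to $(\ph-1)\ph^{-1}b$, so they are equal. The corestriction is therefore $\ph^{-1}(b;c/\mu)$. As $\ph$ acts trivially on cohomology, the class is fixed.

The affinoid algebra of $V^\rig$ is a principal ideal domain. So $H^1(V^\rig)$ is its group of units modulo $p^n$th powers, and corestriction is the norm. The units are
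\[
\CC^\times\,w^{\ZZ}\,(1-w)^{\ZZ}\,(1+\mathfrak m_\CC\OO(V)).
\]
The norm fixes $w$ and $1-w$ up to sign. For $|h|<1$, it sends $1+h$ to an element $1+h'$ with $|h'|\le\max(|h|^p,|\zeta_p-1||h|)$. After enough iterations, $1+h$ thus becomes a $p^n$th power. Hence every fixed class has the form $s\{1-w\}+s'\{w\}$.

Finally, formula \eqref{rj} with $j=0$ defines, by continuity, a $\gamma$-invariant linear functional $r_0\colon\EE(V_\infty)\to W_n(\CC^\flat)$. So $(u;v)\mapsto r_0(u)$ is a homomorphism on $H^1(V^\rig)$. It sends $(b;c/\mu)$ to $1$, and it kills $\{w\}$, which is represented by $(\pm1;0)$. Therefore $s$ is a unit.\qed

\end{document}
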